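\documentclass[reqno,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\title[The dimension of lacunary graphs]{The Hausdorff dimension of the graph of a lacunary trigonometric series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\osc}{osc}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
Let $f(x)=\sum_n a_n\cos(2\pi(b_nx+\theta_n))$ be H\"older continuous, with real frequencies satisfying $\inf_n b_{n+1}/b_n>1$. We prove that the Hausdorff dimension of the graph of $f$ equals its lower box dimension, and we compute it from the $a_n$ and $b_n$. No self-similarity, arithmetic structure or randomness is assumed. The formula contains the known results for the classical Weierstrass function, with any real base and any phases.
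\end{abstract}
\maketitle

\section{Introduction}

For $b>1$ and $\lambda\in(1/b,1)$, Mandelbrot conjectured that the graph of
\[
W_{\lambda,b}(x)=\sum_{n=0}^\infty\lambda^n\cos(2\pi b^nx)
\]
has Hausdorff dimension $2+\log\lambda/\log b$. Bara\'nski, B\'ar\'any and Romanowska \cite{BBR} proved this for integer $b$ and $\lambda$ in an interval $(\lambda_b,1)$, and Keller \cite{Keller} found a proof that avoids Ledrappier--Young theory. The conjecture has since been settled. For integer $b$, Shen \cite{Shen} removed the restriction on $\lambda$. The cosine was then replaced by analytic periodic functions by Ren and Shen \cite{RS}, and by $C^r$ functions, $r>1$, by Li, Pan, Tong and Xu \cite{LPTX}. Real bases were treated by Iuzhakov, for the cosine with arbitrary phases (we rely on the account in \cite[Section~1]{Liu}), and by Liu \cite{Liu} for analytic functions. Random phases had been handled earlier by Hunt \cite{Hunt}.

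In these results the frequencies and the amplitudes are geometric sequences. The deterministic proofs use an expanding circle map or, in \cite{Liu}, the algebraic relations among the powers of $b$. Neither is available for a general series with Hadamard gaps,
\begin{equation}\label{eq:f}
f(x)=\sum_{n=1}^\infty a_n\cos(2\pi(b_nx+\theta_n)),\qquad a_n>0,\quad b_{n+1}\ge qb_n>0,\quad q>1 .
\end{equation}
Non-geometric frequencies were first studied by Besicovitch and Ursell \cite{BU}. Bara\'nski \cite{Bar} determined the dimension when $b_{n+1}/b_n\to\infty$ and $a_{n+1}/a_n\to0$. To our knowledge the general case has remained open, even for $a_n=b_n^{-\alpha}$ and $2\le b_{n+1}/b_n\le3$. Here we settle it for every H\"older continuous series \eqref{eq:f}.

We measure by an entropy defect how far the values of a lacunary sum are from filling their range. Suppose that the largest defect per scale is positive, and let $F$ be nearly extremal. A shift of the phases changes $F$ by another lacunary sum $P$. If $P$ is smoother than $F$ over some range of scales, extremality implies that the values of $P$ carry more information than those of $F$. The shift then moves overlapping parts of the distribution of $F$ by different amounts. We show that this can happen at few scales only. On the other hand, a pigeonhole argument produces such shifts at many scales, whatever the frequencies are.

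Several ingredients have predecessors. The passage from distributions of values to the graph parallels \cite{Keller,Liu}, and we telescope entropies as in \cite{HS}. The compact group of phases appears in \cite{Liu}, where translations supplied by algebraic conjugates of $b$ are used to compare series with different amplitudes. That overlaps force a projection to have full dimension is the theme of \cite{RS,LPTX}. In place of their inverse theorems we use a Lipschitz test function of a kind familiar from differentiability theory \cite{ACP}. Our Cantor set combines the constructions of \cite{MW,Bar} with a device of Kahane, Weiss and Weiss \cite{KWW}. The new step is Proposition~\ref{prop:main}.

\section{The main results}

Logarithms are taken to base $2$. For $f$ as in \eqref{eq:f} put
\[
\omega(r):=\sup_n\,a_n\min(1,b_nr).
\]

\begin{theorem}\label{thm:main}
Let $f$ be given by \eqref{eq:f}, with arbitrary $\theta_n\in\R$, and assume that $a_n=O(b_n^{-\tau})$ for some $\tau\in(0,1]$. Then the graph $\Gamma$ of $f$ over any compact interval of positive length satisfies
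\[
\dim_H\Gamma=\underline{\dim}_B\Gamma=2-\limsup_{r\to0}\frac{\log\omega(r)}{\log r}.
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $a_n=b_n^{-\alpha+o(1)}$ with $0<\alpha<1$, and let $L=\limsup_n\log b_{n+1}/\log b_n\in[1,\infty]$. Then
\[
\dim_H\Gamma=1+\frac{1-\alpha}{1-\alpha+\alpha L}.
\]
In particular, $\dim_H\Gamma=2-\alpha$ whenever the ratios $b_{n+1}/b_n$ are bounded.
\end{corollary}

\begin{remark}
Taking $a_n=\lambda^n$ and $b_n=b^n$ gives the results on the cosine in \cite{BBR,Keller,Shen} and that of Iuzhakov. For $a_n=b_n^{-\alpha}$ and $b_{n+1}/b_n\to\infty$ the corollary is due to Bara\'nski \cite{Bar}. The theorem also covers frequencies such as $2^n+n$ or $\lfloor b^n\rfloor$, and every subseries of $W_{\lambda,b}$. It applies to $\sum\lambda^ng(b^nx+\theta_n)$ for every trigonometric polynomial $g$, since the distinct numbers $jb^n$, $1\le j\le\deg g$, have Hadamard gaps. Unlike \cite{RS,LPTX,Liu}, we do not treat more general periodic functions $g$.
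\end{remark}

\section{Proofs}

Section~\ref{sec:lac} collects estimates for lacunary sums. In Section~\ref{sec:defect} we define the defect and state Proposition~\ref{prop:main}. Sections~\ref{sec:tel} and~\ref{sec:cantor} derive the theorem from it, and Section~\ref{sec:last} proves it.

We fix $q>1$ and write $e(t)=e^{2\pi it}$. Lebesgue measure is denoted by $m$. Unless stated otherwise, $C,c>0$ depend only on $q$ and may change from line to line. \emph{Levels} are integers, and an interval of level $u$ has length $2^{-u}$.

\subsection{Lacunary sums}\label{sec:lac}

By a \emph{series} we mean a function
\[
F(x)=\beta x+\Re\sum_nc_ne(b_nx),\qquad \beta\in\R,\quad\sum|c_n|<\infty,\quad b_{n+1}\ge qb_n>0 .
\]
Coefficients may vanish. If the sum is finite, $F$ is a \emph{polynomial}. Put
\[
s_F(u)=\Big(\beta^2+\sum_n|c_n|^2\min(2^u,b_n)^2\Big)^{1/2},\qquad\sigma_F(u)=2^{-u}s_F(u),\qquad p_F(u)=\lfloor-\log\sigma_F(u)\rfloor .
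\]
We omit the index $F$ when possible. The function $s$ is nondecreasing and $\sigma$ is nonincreasing. Hence the \emph{profile} $p$ of a nonconstant series has increments $0$ or $1$. We write $F=F_{\le u}+F_{>u}$, where $F_{>u}$ consists of the terms with $b_n\ge B2^u$ and $B$ is the constant of the next lemma. For $S=\beta+\Re\sum c_ne(b_nx)$ let $\|S\|=(\beta^2+\sum|c_n|^2)^{1/2}$.

\begin{lemma}\label{lem:PZ}
There are $B\ge2$ and $c_0\in(0,1)$ such that, if $R=\Re\sum c_ne(b_nx)$ with $b_1\ge B$ and $\|R\|<\infty$, and if $x$ is uniform in an interval of length at least $1$, then
\[
\E R^4\le C\|R\|^4\qquad\text{and}\qquad\Pr(R\ge c_0\|R\|)\ge c_0 .
\]
\end{lemma}

\begin{proof}
If the real numbers $\xi_j$ are $\rho$-separated, the mean of $|\sum z_je(\xi_jx)|^2$ over such an interval differs from $\sum|z_j|^2$ by at most $\rho^{-1}\sum|z_j|^2$ \cite{MV}. For large $B$ this gives $\E R^2\ge\|R\|^2/4$. Split $(b_n)$ into boundedly many subsequences with ratios at least $3$. In each of them the sums $b_n+b_{n'}$, $n'\le n$, are $B$-separated, which gives the fourth moment bound. By H\"older's inequality $\E|R|\ge c\|R\|$, whereas $|\E R|\le C\|R\|/B$. For large $B$ the Paley--Zygmund inequality for $R_+$ finishes the proof.
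\end{proof}

In particular, a series with $b_1\ge B$ satisfies
\begin{equation}\label{eq:incr}
\int_0^1|F(x+h)-F(x)|^2\,dx\le C\sigma_F(u)^2\qquad(|h|\le2^{-u}).
\end{equation}
For $R$ as in the lemma, the oscillation of $R_{\le u}$ on an interval of level $u$ is at most $\osc_R(u):=2\pi2^{-u}\sum_{b_n<B2^u}|c_n|b_n$. By Cauchy--Schwarz,
\begin{equation}\label{eq:cut}
\sum_u\osc_R(u)^2\le C\sum_u\sum_{b_n<B2^u}|c_n|^2b_n2^{-u}\le C\|R\|^2 .
\end{equation}

The next lemma is a uniform version of Zygmund's uniqueness theorem \cite[Chapter~V]{Zyg}. For integer frequencies Nazarov \cite{Naz} proved a quantitative form. We need real frequencies.

\begin{lemma}\label{lem:small}
For each $\varepsilon>0$ there is $\delta\in(0,1)$ such that every finite sum $S=\beta+\Re\sum c_ne(b_nx)$ with $b_1\ge B$ satisfies $\delta\|S\|\le|S|\le\|S\|/\delta$ on a subset of $[0,1]$ of measure at least $1-\varepsilon$.
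\end{lemma}

\begin{proof}
Chebyshev's inequality gives the upper bound, and also the lower bound if $\|S-\beta\|/\|S\|$ is small. So it suffices to exclude a sequence $\beta_k+R_k$ with $\|R_k\|=1$ that tends to $0$ uniformly on sets $E_k\subset[0,1]$ of measure at least some $\varepsilon>0$. For $t\in\{\frac12,\frac14,\dots\}$ let $u_k(t)\ge0$ be the largest level with $\|(R_k)_{>u}\|\ge t$. We may assume that $u_k(t')-u_k(t)$ converges in $[0,\infty]$ whenever $t'<t$.

\emph{Case 1: for some $t$ all these limits are finite.} Choose a dyadic interval of level $u_k(t)$ in which $E_k$ has density at least $\varepsilon$, and rescale it to $[0,1]$. The rescaled functions have the form
\[
\text{const}+\Re\sum_{b_n<B}c_n(e(b_nx)-1)+\Re\sum_{b_n\ge B}c_ne(b_nx).
\]
The two sums are bounded in $L^2[0,1]$, so the constants are bounded too. The last sums have norm at least $t$ and uniformly small tails. Hence a subsequence converges in $L^2[0,1]$ to a function $\varphi$ of the same form, possibly with a two-sided lacunary sequence, and with $0<\sum|c_n|^2\le1$. It vanishes on a set $E\subset[0,1]$ of positive measure.

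Each unit interval contains boundedly many differences $\xi-\xi'$ of distinct elements of $\{\pm b_n:b_n\ge B\}$, counted with multiplicity. So $\sum|\widehat{1_E}(\xi-\xi')|^2<\infty$. Expanding the square and using the fourth moment bound, we find $n_0$ such that
\[
\int_{E'}Q^2\ge\tfrac14m(E)\|Q\|^2
\]
for all sums $Q$ with frequencies $b_n$, $n\ge n_0$, and all $E'\subset E$ with $m(E\setminus E')$ small enough. Write $\varphi=G+P$, where $P$ collects the terms with $n\ge n_0$. Then $G$ is entire and $|G^{(j)}|\le C(2\pi b_{n_0}/q)^j$ on $\R$ for $j\ge1$. The $j$-th difference of $\varphi$ with step $h$ vanishes on $E'=\bigcap_{i=0}^j(E-ih)$. Take for $Q$ the $j$-th difference of $P$ and let $h\to0$. This gives $|c_n|b_n^j\le C(b_{n_0}/q)^j$ for $n\ge n_0$ and all $j$, so $P=0$. Thus $\varphi$ is entire (which is obvious if its frequencies are bounded) and vanishes identically. As $\varphi'$ is an absolutely convergent trigonometric series, all $c_n$ vanish, a contradiction.

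\emph{Case 2: each $t$ has a $t'<t$ with infinite limit.} Fix $l$ with $(1-c_0/2)^{l-1}<\varepsilon/2$, and such pairs $t_1>t_1'>\dots>t_l>t_l'$ with all $t_{i+1}/t_i'$ sufficiently small. By \eqref{eq:cut} there are levels $w_i\in(u_k(t_i),u_k(t_i')]$ with $\osc_{R_k}(w_i)\to0$. Dropping the index $k$, we have $t_i'\le\|R_{>w_i}\|<t_i$ and
\[
\beta+R=M_i+R_{>w_i}+o(1),
\]
where $M_i$ is constant on the dyadic intervals of level $w_i$. By Chebyshev's inequality, $Z_i=\{|R_{>w_{i+1}}|>c_0t_i'/4\}$ has density at most $\min(c_0/2,\varepsilon/(2l))$ in each of these intervals. Put $A_i=\{|M_{i+1}|\le c_0t_i'/2\}$. For large $k$ we have $E_k\subset A_i\cup Z_i$, and $|M_i+R_{>w_i}|<c_0t_i'$ on $A_i\setminus Z_i$. By Lemma~\ref{lem:PZ} for $\pm R_{>w_i}$, the set $A_i$ has density at most $1-c_0/2$ in each dyadic interval of level $w_i$. Since it is a union of dyadic intervals of level $w_{i+1}$, we obtain $m(E_k)\le(1-c_0/2)^{l-1}+\varepsilon/2<\varepsilon$, again a contradiction.
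\end{proof}

\subsection{The entropy defect}\label{sec:defect}

As in \cite{Wang}, we average entropy over translated partitions. Take a random dyadic grid on $\R$, with cells of all levels, whose law is translation invariant. For a real random variable $Y$ independent of the grid, let $Y_v$ be the cell of level $v$ containing $Y$. \emph{All entropies $H$ and mutual informations $I$ are conditional on the grid.} They do not change when a constant is added to $Y$.

For $v\le v'$, the quantity $H(Y_{v'}|Y_v)$ lies in $[0,v'-v]$ and is concave in the law of $Y$. Computing $H(Y_v)$ with any fixed grid changes it by at most $1$. Two points $y,y'$ lie in different cells of level $v$ with probability at most $2^v|y-y'|$. Finally,
\begin{equation}\label{eq:H}
H(Y_v|Y'_v)\le\log(1+2^v\E|Y-Y'|)+C,
\end{equation}
even if $Y'$ depends on the grid, because an integer valued variable $D$ has entropy at most $\log(1+\E|D|)+C$.

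Let $F$ be a nonconstant polynomial. Let $\G$ be the closure of $\{(b_nx\bmod1)_n:x\in\R\}$ in the torus, and regard real numbers as elements of $\G$. For $\theta\in\G$ put
\[
F^\theta(x)=\beta x+\Re\sum_nc_ne(\theta_n)e(b_nx).
\]
Let $\theta$ be Haar distributed and $X$ uniform in $[0,1)$, independent of each other and of the grid. For $u\ge0$ set
\[
Y=F^\theta(X),\qquad x_u=2^{-u}\lfloor2^uX\rfloor,\qquad X_u=(\theta,x_u).
\]
Since $\theta+x_u$ is Haar distributed, orthogonality and \eqref{eq:H} give
\begin{equation}\label{eq:local}
\E|Y-F^\theta(x_u)|^2\le C\sigma(u)^2,\qquad H(Y_{p(u)}|X_u)\le C .
\end{equation}
Define the \emph{defect}
\[
d_F(u,K)=p(u+K)-p(u)-H(Y_{p(u+K)}\,|\,Y_{p(u)},X_u)\in[0,K].
\]
It equals $d_G(0,K)$ for $G(x)=F(2^{-u}x)$. Conditioning lowers entropy, so
\begin{equation}\label{eq:sub}
d_F(u,K+K')\le d_F(u,K)+d_F(u+K,K').
\end{equation}
Let $\Delta(K)$ be the supremum of $d_F(0,K)$ over all nonconstant polynomials. Then
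\begin{equation}\label{eq:lower}
H(Y_{p(u+K)}|X_u)\ge p(u+K)-p(u)-\Delta(K),
\end{equation}
and by \eqref{eq:sub} the limit $\Delta:=\lim_K\Delta(K)/K=\inf_K\Delta(K)/K\in[0,1]$ exists.

\begin{proposition}\label{prop:main}
$\Delta=0$ for every $q>1$.
\end{proposition}

\subsection{Telescoping with fixed phases}\label{sec:tel}

The following lemma removes the average over $\theta$. It does not use Proposition~\ref{prop:main}, and it will also enter the proof of that proposition.

\begin{lemma}\label{lem:tel}
For each $\eta\in(0,1)$ there are $\varepsilon_0,C_0>0$ with the following property. Let $F$ be a nonconstant series with $b_1\ge B$, let $0\le t\le N$ be levels, and let $g:[0,1]\to\R$ have Lipschitz constant at most $\varepsilon_0s_F(t)$. If $X$ is uniform in $[0,1]$ and $Y=F(X)+g(X)$, then
\[
H(Y_{p(N)})\ge p(N)-p(t)-(\Delta+\eta)N-C_0 .
\]
\end{lemma}

\begin{proof}
Let $U$ be uniform in $[0,1]$. We first claim that for all $K,M$ there is $T=T(K,M)\ge1$ such that every nonconstant polynomial $G$ with frequencies in $[2^{-M},B2^K]$ satisfies
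\begin{equation}\label{eq:block}
\frac1T\int_a^{a+T}H\big(G(x+U)_{p_G(K)}\big)\,dx\ge p_G(K)-p_G(0)-\Delta(K)-C\qquad(a\in\R).
\end{equation}
Multiplying by a power of $2$, we may assume $\frac12\le\sigma_G(0)\le1$. The parameters of $G$ then range over a compact set that is invariant under translations of $x$. For fixed $G$, the entropy of $G^\theta(U)_{p_G(K)}$ is continuous in $\theta$. Equidistribution of $\R$ in $\G$ and \eqref{eq:lower} therefore give \eqref{eq:block} for $a=0$ and some length $T_G$. By \eqref{eq:H} this persists in a neighbourhood of $G$, with a larger $C$. So finitely many lengths suffice for all $G$. A long interval can be tiled successively by intervals of the appropriate lengths, up to a bounded remainder. This proves the claim.

Take $\delta$ from Lemma~\ref{lem:small} for $\varepsilon=\eta/4$. Let $K$ be large in terms of $\eta$ and $\delta$, and put $\varepsilon_0=2^{-K}$. Choose integers $0=M_0<\dots<M_{4^K}$ with $2^{M_{i+1}}\ge2^KT(K,M_i)$. We show that
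\begin{equation}\label{eq:step}
H(Y_{p(u+K)}|Y_{p(u)})\ge p(u+K)-p(u)-(\Delta+\eta)K
\end{equation}
for all $u\ge t$ that exceed a constant depending only on $\eta$ and $q$. Summing over a progression with step $K$ then proves the lemma. We may assume $\sigma(u)>4\sigma(u+K)$, as otherwise \eqref{eq:step} is trivial.

Put $Y^x=(F+g)(x+2^{-u}U)$. By concavity, \eqref{eq:incr} and \eqref{eq:H}, the left side of \eqref{eq:step} is at least
\begin{equation}\label{eq:int}
\int_0^{1-2^{-u}}H(Y^x_{p(u+K)})\,dx-C .
\end{equation}
For some $i<4^K$ the polynomial $R=F_{\le u-M_i}-F_{\le u-M_{i+1}}$ has $\sigma_R(u)\le2^{-K}\sigma(u)\le\sigma(u+K)$. Let $S=(F_{\le u-M_{i+1}})'$ and $Q=F_{\le u+K}-F_{\le u-M_i}$. Divide the domain of integration into blocks of length $2^{-u}T(K,M_i)$ and a remainder. For large $u$, blocks of total length at least $1-\eta/2$ contain a point $x_*$ with $\delta\|S\|\le|S(x_*)|\le\|S\|/\delta$. On such a block put $G(x)=S(x_*)x+Q(x)$. Then
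\[
\sigma_G(u+K)\le C\sigma(u+K)/\delta,\qquad\sigma(u)\le C\sigma_G(u)/\delta+2\sigma(u+K),
\]
so that $\sigma_G(u)\ge c\delta\sigma(u)$. By \eqref{eq:block}, rescaled, the mean of $H(G(x+2^{-u}U)_{p(u+K)})$ over the block is at least
\[
p(u+K)-p(u)-\Delta(K)-2\log(1/\delta)-C .
\]
Since $|S'|\le C2^{u-M_{i+1}}s(u)$, we have $|S-S(x_*)|\le C2^{-K}s(u)$ within distance $2^{-u}$ of the block. Combine this with \eqref{eq:incr} for $R$ and $F_{>u+K}$ and with the bound on $g$. It follows that the increment of $F+g-G$ from $x$ to $x+2^{-u}U$ has expected modulus at most $C\sigma(u+K)$ after integration over all these blocks. By \eqref{eq:H} and Jensen's inequality, \eqref{eq:int} is thus at least $p(u+K)-p(u)-\eta K/2-\Delta(K)-2\log(1/\delta)-C$. For large $K$ this gives \eqref{eq:step}.
\end{proof}

\subsection{A Cantor set carrying the dimension}\label{sec:cantor}

We now prove Theorem~\ref{thm:main}, assuming $\Delta=0$. In this subsection constants may depend on $f$, and $s,\sigma,p$ refer to $f$. An affine change of $x$ and the removal of finitely many terms alter the graph by a bi-Lipschitz map and $\omega$ by a bounded factor. So we may work over $[0,1]$ and assume $b_1\ge B$.

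There are $O(u)$ frequencies below $2^{u/\tau}$, and the amplitudes of the others sum to $O(2^{-u})$. Hence, for $u\ge1$, we have $\omega(2^{-u})\le\sigma(u)\le Cu\,\omega(2^{-u})$, and $f$ oscillates by at most $\rho(u):=Cu2^{-p(u)}$ on intervals of level $u$. Also $\tau u-o(u)\le p(u)\le u+C$. So $Cu2^{2u-p(u)}$ squares of side $2^{-u}$ cover $\Gamma$, which gives the upper bound for $\underline{\dim}_B\Gamma$. By the mass distribution principle, it remains to find a probability measure on $\Gamma$ that gives every such square mass at most
\begin{equation}\label{eq:goal}
2^{-2u+p(u)+o(u)} .
\end{equation}

\subsubsection{Avoiding small slopes}
Let $S_u=(f_{\le u})'$ and $t_j=2Aj^6$, where $A$ is a large integer. Put $u_0=0$. For $j\ge1$, \eqref{eq:cut} provides $u_j\in[t_j-Aj^4,t_j]$ such that $S_{u_j}$ oscillates by at most $\varepsilon_j\|S_{t_j}\|$ on intervals of level $u_j$, with $\varepsilon_j=CA^{-1/2}j^{-2}$. Fix $A$ so that $\sum\varepsilon_j\le c_0/2$. The numbers $N_j=u_{j+1}-u_j$ are of order $j^5$. Call a dyadic interval $J$ of level $u_j$ \emph{admissible} if
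\[
S_{u_j}\ge c_0\|S_{u_j}\|-(\varepsilon_1+\dots+\varepsilon_j)\|S_{t_j}\|\quad\text{on }J .
\]
The interval $[0,1]$ is admissible, since $S_0=0$.

On an admissible $J$ write $f=F+g$, where $F(x)=\beta x+f_{>u_j}(x)$ and $\beta$ is a value of $S_{u_j}$ on $J$. Then $\beta\ge\frac{c_0}2\|S_{t_j}\|-c_0\|S_{t_j}-S_{u_j}\|$, and hence $\|S_{t_j}\|\le Cs_F(t_j)$. Moreover $|\beta|\le C\sqrt{u_j}\,\|S_{u_j}\|$ by Cauchy--Schwarz. It follows that $p_F=p+O(\log j)$ on $[t_j,\infty)$ and that $|g'|\le C\varepsilon_js_F(t_j)$ on $J$. Lemma~\ref{lem:tel}, rescaled to $J$, shows that for $X$ uniform in $J$,
\[
H\big(f(X)_{p(u_{j+1})}\big)\ge p(u_{j+1})-p(u_j)-o(N_j),
\]
uniformly in $J$. The same holds for the standard dyadic grid, which we now use.

The set $f(J)$ meets at most $2^{p(u_{j+1})-p(u_j)+o(N_j)}$ cells of level $p(u_{j+1})$. So there are $\eta_j\to0$, independent of $J$, such that the cells of probability greater than $2^{p(u_j)-p(u_{j+1})+\eta_jN_j}$ have total probability at most $c_0/2$. Let $\Omega_J$ be the set of $x\in J$ for which $f(x)$ avoids these cells and
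\[
(S_{u_{j+1}}-S_{u_j})(x)\ge c_0\|S_{u_{j+1}}-S_{u_j}\| .
\]
By Lemma~\ref{lem:PZ}, $\Omega_J$ has density at least $c_0/2$ in $J$. The \emph{children} of $J$ are the dyadic intervals of level $u_{j+1}$ in which $\Omega_J$ has density at least $c_0/4$. They fill a fraction at least $c_0/4$ of $J$. They are admissible, by the triangle inequality for $\|\cdot\|$ and the choice of $u_{j+1}$.

\subsubsection{The mass of a square}
Starting from $[0,1]$, divide the mass of each interval equally among its children. The resulting measure $\mu$ gives intervals of level $u_j$ mass at most $2^{-u_j+O(j)}$. Fix $y\in\R$. On a child of $J$ that contains a point with $|f-y|\le2^{-p(u_{j+1})}$, all values of $f$ lie within $2\rho(u_{j+1})$ of $y$. This range meets $O(u_{j+1})$ cells. By the definition of $\Omega_J$, such children carry at most the fraction
\begin{equation}\label{eq:fraction}
2^{p(u_j)-p(u_{j+1})+o(N_j)}
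\end{equation}
of $\mu(J)$.

Lift $\mu$ to $\Gamma$ and consider a square of side $2^{-u}$, where $u_i\le u<u_{i+1}$. Let $l$ be the largest index with $p(u_l)\le u$. Then $u_l=O(u)$, $p(u_l)=u-o(u)$ and $u_i=u-o(u)$. The square lies over at most three dyadic intervals of level $u_i$. Using \eqref{eq:fraction} for $i\le j<l$, we bound its mass by $2^{-u_i+p(u_i)-p(u_l)+o(u)}$. This bound also holds, trivially, if $l\le i$. It is \eqref{eq:goal}, so Theorem~\ref{thm:main} is proved.

For Corollary~\ref{cor}, let first $a_n=b_n^{-\alpha}$. For $b_n\le1/r\le b_{n+1}$ we have $\omega(r)=\max(b_n^{1-\alpha}r,b_{n+1}^{-\alpha})$. The ratio $\log\omega(r)/\log r$ is largest where the two terms agree. There it equals $\alpha L_n/(1-\alpha+\alpha L_n)$, with $L_n=\log b_{n+1}/\log b_n$. The general case follows by comparison with the exponents $\alpha\pm\varepsilon$.

\subsection{Proof of Proposition~\ref{prop:main}}\label{sec:last}

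Assume that $\Delta>0$. For each $N$ choose a polynomial $F=F_N$ with
\begin{equation}\label{eq:extremal}
d_F(0,N)\ge\Delta N-1 .
\end{equation}
We use the notation of Section~\ref{sec:defect} for this $F$ and write $d=d_F$. The number $N$ is always chosen large in terms of all other parameters.

\subsubsection{Typical levels}
Let $i(u,K)=I(X_{u+K};Y_{p(N)}|X_u)$. Call $u$ \emph{$(K,\varepsilon)$-typical} if $0\le u\le N-K$ and
\begin{equation}\label{eq:typ}
i(u,K)+(\Delta-\varepsilon)K\le p(u+K)-p(u)\le(1-\gamma)K ,
\end{equation}
where $\gamma$ is the constant of the following lemma.

\begin{lemma}\label{lem:typ}
There is $\gamma\in(0,1)$ such that, for $0<\varepsilon\le\Delta/4$, for $K$ large in terms of $\varepsilon$ and for large $N$, all but $\varepsilon N$ levels in $[0,N]$ are $(K,\varepsilon)$-typical.
\end{lemma}

\begin{proof}
Put $\Phi(u)=p(N)-p(u)-H(Y_{p(N)}|X_u)$. This function is $1$-Lipschitz, $\Phi(0)\ge\Delta N-C$ and $\Phi(N)\le0$. By \eqref{eq:local} we have $i(u,K)\ge H(Y_{p(u+K)}|X_u)-C$ for $u\le N-K$, and so
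\[
\Phi(u)-\Phi(u+K)=p(u+K)-p(u)-i(u,K)\le d(u,K)+C\le(\Delta+\varepsilon^2/2)K
\]
for large $K$. The average of the left side over $u$ is at least $\Delta K-o(1)$ as $N\to\infty$. By Markov's inequality, the first inequality in \eqref{eq:typ} holds for all but $\varepsilon N$ levels. It implies $d(u,K)\ge\frac34\Delta K-C$, and we show that this forces the second one.

Take $\delta$ from Lemma~\ref{lem:small} for the value $\Delta/4$, and let $K_0$ be large. Call $w\ge0$ \emph{smooth} if $s(w)^2-s(w-K_0)^2\le4^{-K_0}s(w)^2$. Since $B\ge2$, this implies $s_{F_{>w-K_0}}(w)\le2^{1-K_0}s(w)$. So $S=(F^\theta_{\le w-K_0})'$ satisfies $\|S\|\ge s(w)/2$, and
\[
\E|Y-F^\theta(x_w)-S(x_w)(X-x_w)|\le C2^{-K_0}\sigma(w)\le C\sigma(w+K_0).
\]
Lemma~\ref{lem:small}, applied on a long interval and averaged over $\theta$, gives $|S(x_w)|\ge\delta s(w)/2$ with probability at least $1-\Delta/4$. By \eqref{eq:H} and \eqref{eq:local},
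\[
d(w,K_0)\le\Delta K_0/4+\log(1/\delta)+C\le\Delta K_0/2
\]
for a suitable $K_0$ that does not depend on $\varepsilon$. If $p(u+K)-p(u)>(1-\gamma)K$, then $\log s$ grows by at most $\gamma K+1$ on $[u,u+K]$. So at most $C4^{K_0}(\gamma K+1)$ of the levels $u+jK_0$ in this range are not smooth. Now \eqref{eq:sub} gives $d(u,K)\le\Delta K/2+CK_04^{K_0}(\gamma K+1)$, which is impossible for small $\gamma$ and large $K$.
\end{proof}

\subsubsection{Porous levels}
Call $v$ \emph{$(\varepsilon,L)$-porous} if there is a $1$-Lipschitz function $\psi:\R\to\R$, depending measurably on $\theta$ and the grid, such that $|\psi|\le2^{L-v}$ and, with probability at least $1-\varepsilon$, we have $\psi'=1$ on the $(2^{-v}/\varepsilon)$-neighbourhood of $Y$.

\begin{lemma}\label{lem:por}
For each $\varepsilon\in(0,1)$ there is $L$ such that, for large $N$, all but $\varepsilon N$ levels in $[p(0),p(N)]$ are $(\varepsilon,L)$-porous.
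\end{lemma}

\begin{proof}
Let $\eta$ be a small multiple of $\varepsilon^2\Delta$, with constants $\varepsilon_0,C_0$ from Lemma~\ref{lem:tel}. Choose integers $L_0$ with $2^{-L_0}\le\eta$, then a large $t$, and then $\ell\ge(t+L_0+C_0)/\eta$. Let $w_0<\dots<w_n$ be the levels of one residue class modulo $\ell$ in $[0,N]$. By Lemma~\ref{lem:typ} we can choose the class so that at most $2\eta n$ of them are not $(t,\eta)$-typical.

Put $v_j=p(w_j)-L_0$, and let $\cA_j$ be the $\sigma$-algebra generated by $\theta$, the grid and $Y_{v_j}$. Let $\pi_j$ be the mass of the cell $Y_{v_j}$ under the law of $Y$ given $\theta$, and set
\[
\Lambda_j=v_{j+1}-v_j+\log(\pi_{j+1}/\pi_j),\qquad D_j=\E(\Lambda_j|\cA_j)\in[0,\ell].
\]
By \eqref{eq:extremal}, $\sum_{j<n}\E D_j\ge\Delta N-C\ell$. We claim that
\begin{equation}\label{eq:Dj}
\E(D_j-\Delta\ell)_+\le C\eta\ell\qquad\text{if $w=w_j$ is $(t,\eta)$-typical.}
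\end{equation}

On $[x_w,x_w+2^{-w}]$, the Lipschitz constant of $F^\theta_{\le w}$ is at most $|(F^\theta_{\le w})'(x_w)|+Cs(w)$. With probability at least $1-\eta$ this is at most $Cs(w)/\eta$. By \eqref{eq:typ}, $s(w+t)\ge2^{\gamma t-1}s(w)$. So, if $t$ is large, the profile of $F_{>w}$ differs from $p$ by at most $1$ on $[w+t,\infty)$, and on the event just described Lemma~\ref{lem:tel} applies, after rescaling, to $F^\theta_{>w}$ with $g=F^\theta_{\le w}$. On this event, the entropy of $Y_{v_{j+1}}$ given the values of $X_w$ and of the grid is at least $v_{j+1}-v_j-(\Delta+C\eta)\ell$.

Define $D^*$ like $D_j$, but conditioning on $X_w$ in place of $\theta$. The last estimate and \eqref{eq:local} give
\[
\E\big(\E(D^*|X_w,\text{grid})-\Delta\ell\big)_+\le C\eta\ell .
\]
By concavity, $D_j\le\E(D^*|\cA_j)$. By \eqref{eq:local}, $Y$ and $F^\theta(x_w)$ lie in the same cell of level $v_j$ except with probability $C2^{-L_0}$. Hence the event $\{D_j>\Delta\ell\}\in\cA_j$ differs by probability at most $C\eta$ from an event determined by $X_w$ and the grid. Integrating $D^*-\Delta\ell$ over it proves \eqref{eq:Dj}.

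Consequently the average over $j$ of $\E|D_j-\Delta\ell|$ is at most $C\eta\ell$. The $\Lambda_j-D_j$ are martingale differences. Their second moments are at most $C\ell^2$, because a cell of level $v_j$ has at most $2^\ell$ subcells of level $v_{j+1}$. For $k=\lceil\eta^{-2}\rceil$, the average over $j$ of $\E|\Lambda_j+\dots+\Lambda_{j+k-1}-k\Delta\ell|$ is therefore at most $C\eta k\ell$. So, outside a proportion $C\eta/(\varepsilon\Delta)$ of the indices $j$,
\[
\Pr(\Lambda_j+\dots+\Lambda_{j+k-1}\ge1)\ge1-\varepsilon/2 .
\]

Fix such a $j$. Given $\theta$ and the grid, call a cell of level $v_{j+k}$ \emph{heavy} if its mass per unit length is positive and at least twice that of the surrounding cell of level $v_j$. Then $Y$ lies in a heavy cell with probability at least $1-\varepsilon/2$, and heavy cells fill at most half of each cell of level $v_j$. Let $\psi$ vanish at the endpoints of each cell of level $v_j$, with slope $1$ on its heavy subcells and a constant slope in $[-1,0]$ on the rest.

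Let $p(w_{j+k})\le v\le p(w_{j+k+1})$. The probability that $Y$ is within $2^{-v}/\varepsilon$ of an endpoint of $Y_{v_{j+k}}$ is at most $2^{1-L_0}/\varepsilon\le\varepsilon/2$. Thus $v$ is $(\varepsilon,L)$-porous with $L=(k+1)\ell+L_0$. At most $C\eta N/(\varepsilon\Delta)+Ck\ell\le\varepsilon N$ levels are not obtained in this way.
\end{proof}

\subsubsection{Steep pairs are rare}
For $h\in\G$, the difference $P_h=F^h-F$ is a polynomial with coefficients $c_n(e(h_n)-1)$ and no linear term. Write $\sigma_h$ and $p_h$ for $\sigma_{P_h}$ and $p_{P_h}$. Call a pair of levels $(u,v)$ \emph{$(K,\kappa)$-steep} if, for some $h$ with $P_h\ne0$,
\[
p_h(u)=v\qquad\text{and}\qquad p_h(u+K)-p_h(u)\ge p(u+K)-p(u)+\kappa K .
\]

\begin{lemma}\label{lem:steep}
Let $\kappa>0$ and let $K$ be large in terms of $\kappa$. For each $\varepsilon>0$ there is $C_1$ such that, for large $N$, there is a set $V$ consisting of all but at most $\varepsilon N$ levels in $[p(0),p(N)]$ with the following property. For each $(K,\kappa/4)$-typical $u$, at most $C_1$ pairs $(u,v)$ with $v\in V$ are $(K,\kappa)$-steep.
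\end{lemma}

\begin{proof}
We may assume that $\varepsilon$ is small in terms of $K$. Take $L$ from Lemma~\ref{lem:por}, let $V$ be the set of $(\varepsilon,L)$-porous levels in $[p(0),p(N)]$, and let $L'$ be large in terms of $K$ and $L$. Fix a typical $u$ and put
\[
j(v)=I(X_{u+K};Y_{v+L'}\,|\,X_u,Y_{v-L'}).
\]
As $H(X_{u+K}|X_u)=K$, the chain rule gives $\sum_vj(v)\le2L'K$. It therefore suffices to prove that $j(v)\ge c4^{-K-L}$ whenever $v\in V$ and $(u,v)$ is steep.

Take $h$ from the definition of steepness, let $v'=p_h(u+K)\le v+K$, and put
\[
Z=P_h^\theta(X)-P_h^\theta(x_u),\qquad\tilde Z=P_h^\theta(x_{u+K})-P_h^\theta(x_u).
\]
By \eqref{eq:local} and \eqref{eq:lower} for $P_h$,
\[
\E Z^2\le C4^{-v},\qquad\E|Z-\tilde Z|\le C2^{-v'},\qquad I(X_{u+K};Z_{v'}|X_u)\ge v'-v-\Delta(K)-C .
\]
Let $\cG$ be generated by $X_u$, the grid and $Y_{v-L'}$. Since $v\le p(N)$, the chain rule, \eqref{eq:typ} and $\Delta(K)\le(\Delta+\kappa/4)K$ give
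\[
H(Z_{v'}|\cG)\ge I(X_{u+K};Z_{v'}|X_u)-i(u,K)\ge\kappa K/2-C .
\]
By \eqref{eq:H}, $\E|Z-\E(\tilde Z|\cG)|\ge(c2^{\kappa K/2}-1)2^{-v'}$. Let $\chi$ be the sign of $\tilde Z-\E(\tilde Z|\cG)$ and $a=\chi-\E(\chi|\cG)$. Then $a$ is a function of $X_{u+K}$, the grid and $Y_{v-L'}$, with $|a|\le2$ and $\E(a|\cG)=0$. Moreover $\E(a\tilde Z)=\E|\tilde Z-\E(\tilde Z|\cG)|$. Hence, for large $K$,
\begin{equation}\label{eq:corr}
\E(aZ)\ge(c2^{\kappa K/2}-C)2^{-v'}\ge2^{-v-K}.
\end{equation}

We now bound $\E(aZ)$ from above. Let $Y'=Y+Z$, and let $\psi$ witness the porosity of $v$. Then $Z=\psi(Y')-\psi(Y)$ outside an event of probability at most $C\varepsilon$. By Cauchy--Schwarz,
\begin{equation}\label{eq:saw}
\E|Z-\psi(Y')+\psi(Y)|\le C\sqrt\varepsilon\,2^{-v}.
\end{equation}
Up to an error $2^{-v-L'}$, the value $\psi(Y)$ is determined by $\cG$ and $Y_{v+L'}$. By Pinsker's inequality, the joint law of $X_{u+K}$ and $Y_{v+L'}$ given $\cG$ is, on average, within $C\sqrt{j(v)}$ in total variation of the product of its marginals. As $\E(a|\cG)=0$, we obtain
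\begin{equation}\label{eq:pinsker}
|\E(a\psi(Y))|\le C2^{L-v}\big(\sqrt{j(v)}+2^{-L'}\big).
\end{equation}

The same bound holds with $\psi(Y')$ in place of $\psi(Y)$. Indeed, $Y'=F^{\theta+h}(X)-P_h^\theta(x_u)$. By the invariance of Haar measure and of the grid, $j(v)$ does not change when $Y$ is replaced by $Y'$. Obtain $\cG'$ and $a'$ from $\cG$ and $a$ by substituting $Y'_{v-L'}$ for $Y_{v-L'}$, where the function defining $a$ is extended by $0$. These two cells differ with probability at most $C2^{-L'}$, so $\E|a-a'|\le C2^{-L'}$. Making the same substitution in the sign of $\E(a'|\cG')$ shows that also $\E|\E(a'|\cG')|\le C2^{-L'}$. Now the argument for \eqref{eq:pinsker} applies to $a'$, $\cG'$ and $Y'$.

Together with \eqref{eq:corr} and \eqref{eq:saw}, this yields
\[
2^{-K}\le C\sqrt\varepsilon+C2^L\big(\sqrt{j(v)}+2^{-L'}\big).
\]
By the choice of $\varepsilon$ and $L'$, we conclude that $j(v)\ge c4^{-K-L}$.
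\end{proof}

\subsubsection{A region without steep pairs}
We fix parameters in the following order. Here $C_2$ is a constant depending only on $q$, to be specified in \eqref{eq:bohr}.
\begin{itemize}
\item $\kappa_1=\gamma/2$, $\varepsilon_1=\min(\Delta/1000,\gamma/8)$, and $K_1\ge100/(\gamma\Delta)$.
\item $A=\lceil(10C_2K_1+20)/\Delta\rceil$, $\kappa_2=1/(8A)$, $\varepsilon_2=1/(1000A)$, and $K_2\ge K_1$.
\item $\varepsilon_3=1/(10^4AK_1K_2)$.
\end{itemize}
For $i=1,2$, we take $K_i$ so large that Lemma~\ref{lem:typ} holds for $\varepsilon_i$ and Lemma~\ref{lem:steep} holds for $\kappa_i$. Note that $\varepsilon_i\le\kappa_i/4$. Apply Lemma~\ref{lem:steep} in both cases with $\varepsilon=\varepsilon_3$, and intersect the two sets $V$. Then at most $2C_1(N+1)$ steep pairs of the two kinds have typical $u$ and $v\in V$.

Call $v-p(u)$ the \emph{depth} of $(u,v)$. Choose a rapidly increasing sequence $0<k_0<\dots<k_n$, independent of $N$, with $n\ge4C_1/\varepsilon_3$. For some $j$, at most $\varepsilon_3N$ of these pairs have depth in $[k_j,k_{j+1})$. Remove their second coordinates from $V$. Then $V$ omits at most $3\varepsilon_3N$ levels of $[p(0),p(N)]$, and for $i=1,2$:
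\begin{equation}\label{eq:none}
\begin{gathered}
\text{if $u$ is $(K_i,\varepsilon_i)$-typical, $v\in V$ and $k_j\le v-p(u)<k_{j+1}$,}\\
\text{then $(u,v)$ is not $(K_i,\kappa_i)$-steep.}
\end{gathered}
\end{equation}
Put $k'=k_j+2K_1$. Take $K_3\ge100K_2+2(k'+3)/(\gamma\Delta)$ and set $k=2K_3^2$ and $\ell=\lceil8k/\Delta\rceil$. These numbers are determined by $k_j$ and the earlier parameters, so the sequence can be chosen in advance with $k_{j+1}>Ak$.

Call $u$ \emph{good} if $u$ and $u-K$ are $(K,\varepsilon_1)$-typical for both $K=K_1$ and $K=K_3$. For good $u$ and these $K$, the linear term and the frequencies outside $(2^{u-K},2^{u+K})$ contribute at most
\begin{equation}\label{eq:outside}
\sigma(u+K)+2^{-K}\sigma(u-K)\le2^{1-p(u)-\gamma\Delta K/2}
\end{equation}
to the Euclidean norm $\sigma(u)$, by \eqref{eq:typ}. For large $N$ there is a good level $u_0$ such that
\begin{itemize}
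\item[(a)] at most $k$ levels in $[u_0,u_0+\ell]$ are not good;
\item[(b)] at least $Ak/2$ levels in $[u_0-Ak,u_0]$ are good;
\item[(c)] at most $k/16$ levels in $[u_0-Ak,u_0]$ are not $(K_2,\varepsilon_2)$-typical;
\item[(d)] at most $k/(16K_2)$ levels $v$ with $|v-p(u_0)|\le Ak$ lie outside $V$.
\end{itemize}
Indeed, all but $5\varepsilon_1N$ levels in $[0,N]$ are good, and by Markov's inequality each condition fails for at most $N/10$ good levels. For (d) we use that $p$ takes each value at no more than $K_1$ good levels, by \eqref{eq:typ}.

\subsubsection{Many small shifts}
Consider the weighted Bohr sets
\[
\cB(u,v)=\{h\in\G:\sigma_h(u)\le2^{-v}\},
\]
and let $2^{-\cE(u,v)}$ be the Haar measure of $\cB(u,v)$. A measurable set whose differences lie in $\cB(u,v)$ has measure at most $2^{-\cE(u,v)}$. Note also that $\sigma_{h'-h''}\le\sigma_{h'}+\sigma_{h''}$. We claim that
\begin{equation}\label{eq:bohr}
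\cE(u_0,p(u_0)+k)\le C_2K_1k/\Delta\le Ak/10 .
\end{equation}
The proof uses three estimates.

(i) \emph{Always $\cE(u,v)\le\cE(u+1,v+1)$, and $\cE(u,v)=0$ if $v<p(u)$.} This follows from $\sigma_h(u)\le2\sigma_h(u+1)$ and $\sigma_h\le2\sigma$.

(ii) \emph{If $u$ is good and $v-p(u)\le k'$, then $\cE(u,v)\le Ck$.} By \eqref{eq:outside}, the frequencies outside $(2^{u-K_3},2^{u+K_3})$ contribute at most $2^{-v-1}$ to any $\sigma_h(u)$. Divide the circle of each of the $O(K_3)$ remaining coordinates into arcs of length $2^{-K_3-4}$. This splits $\G$ into at most $2^{CK_3^2}$ sets whose differences lie in $\cB(u,v)$.

(iii) \emph{If $u$ is good, all levels in $[v-2K_1,v]$ belong to $V$, and $k'<v-p(u)\le k+\ell$, then}
\[
\cE(u,v)\le\cE(u+K_1,v+3)+CK_1^2 .
\]
To see this, write $K=K_1$. For $h\in\cB(u+K,v+3)$, the vector with the $O(K)$ entries
\[
c_n(e(h_n)-1)\min(1,b_n2^{-u}),\qquad2^{u-K}<b_n<2^{u+K},
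\]
has norm at most $2^{K-v-3}$. Split $\cB(u+K,v+3)$ into at most $2^{CK^2}$ sets on which this vector varies by at most $2^{-v-2}$. It suffices to show that a difference $h$ of two points of one set lies in $\cB(u,v)$.

The listed frequencies contribute at most $2^{-v-2}$ to $\sigma_h(u)$. Those with $b_n\ge2^{u+K}$ contribute at most $\sigma_h(u+K)\le2^{-v-2}$. If $\sigma_h(u)>2^{-v}$, then those with $b_n\le2^{u-K}$ contribute at least $\sigma_h(u)/2$. In that case $\sigma_h(u-K)\ge2^{K-1}\sigma_h(u)$, and \eqref{eq:typ} gives
\[
p_h(u)-p_h(u-K)\ge K-1\ge p(u)-p(u-K)+\kappa_1K .
\]
Also $2^{-v}<\sigma_h(u-K)\le2^{2K-v-2}$, so $p_h(u-K)\in[v-2K,v]$. The pair $(u-K,p_h(u-K))$ then contradicts \eqref{eq:none}. This proves (iii).

Now start at $(u_0,p(u_0)+k)$ and repeat the following step as long as $u\le u_0+\ell$. If $u$ is not good, or some level in $[v-2K_1,v]$ is not in $V$, move from $(u,v)$ to $(u+1,v+1)$. Otherwise stop if $v-p(u)\le k'$, and move to $(u+K_1,v+3)$ if not. By (i) and (iii), the initial value of $\cE$ exceeds its final value by at most $CK_1^2(\ell/K_1+1)$.

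If the path stops, the final value is at most $Ck$ by (ii). Suppose that it passes $u_0+\ell$. By (a) and (d), it has made at most $k+k/4$ moves of the first kind. So it ends with
\[
v\le p(u_0)+\tfrac94k+3(\ell/K_1+1)\le p(u_0)+3k .
\]
Summing $p(u+K_1)-p(u)\ge\frac34\Delta K_1$ over the at least $\frac34\ell$ good levels in $[u_0,u_0+\ell-K_1]$ gives $p(u_0+\ell)\ge p(u_0)+4k$. So the final value is $0$ by (i). In both cases \eqref{eq:bohr} follows, with $C_2$ depending only on $q$.

\subsubsection{The contradiction}
By \eqref{eq:bohr} and Fubini's theorem, there is $\theta\in\G$ such that
\[
\Omega=\{x\in[0,1):\theta+x\in\cB(u_0,p(u_0)+k)\}
\]
has measure at least $2^{-Ak/10}$. We claim that, for some good $w\in[u_0-Ak,u_0]$, two points of $\Omega$ have a difference $h\in[2^{-w-K_1-2},2^{-w-K_1-1}]$. Otherwise, for every such $w$, the set $\Omega$ misses the first or the last quarter of each dyadic interval of level $w+K_1+1$. By (b), at least $Ak/4$ such $w$ have the same parity. This gives $m(\Omega)\le(3/4)^{Ak/4}<2^{-Ak/10}$, which is false.

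Fix these $w$ and $h$. For $2^{w-K_1}<b_n<2^{w+K_1}$ we have $|e(b_nh)-1|\ge2^{-2K_1}$. By \eqref{eq:outside}, $\sigma_h(w)\ge2^{-2K_1-1}\sigma(w)$. Hence the $1$-Lipschitz, integer valued function $z(u)=p_h(u)-p(u)$ satisfies
\[
z(w)\le2K_1+1<k/2,\qquad z(u_0)\ge k-1 .
\]
Choose $w\le w_1<w_2\le u_0$ with $z(w_1)=k/2$, $z(w_2)=k-1$ and $k/2\le z<k$ on $[w_1,w_2]$. Telescoping gives
\[
\sum_{u=w_1}^{w_2-1}\big(z(u+K_2)-z(u)\big)\ge K_2(k/2-1-2K_2)\ge\tfrac38K_2k .
\]
Every term is at most $K_2$, and the terms smaller than $\kappa_2K_2$ contribute at most $K_2k/8$. So the pair $(u,p_h(u))$ is $(K_2,\kappa_2)$-steep for at least $k/4$ levels $u\in[w_1,w_2)$. Its depth lies in $[k/2,k)\subset[k_j,k_{j+1})$.

By \eqref{eq:none}, for each of these levels either $u$ is not $(K_2,\varepsilon_2)$-typical or $p_h(u)\notin V$. The first case occurs at most $k/16$ times, by (c). Since $p_h(u+K_2)>p_h(u)$ at these levels, $p_h$ takes each value at no more than $K_2$ of them. So the second case occurs at most $k/16$ times, by (d). We obtain $k/4\le k/8$, which is absurd. Hence $\Delta=0$.\qed

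\end{document}
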